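\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Nef}{Nef}
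\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\gen}{gen}
\newcommand{\Psef}{\overline{\Eff}}
\newcommand{\MovC}{\overline{\Mov}}

\begin{document}
\title[Generic and non-generic pairs]{The Generalised Cone Conjecture:\\ generic and non-generic pairs in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rationally connected klt Calabi--Yau generalised pairs, of any dimension, admit a group acting on the pseudoeffective cone with a rational polyhedral fundamental domain. For every other such pair, its small modifications are dense in a family whose very general member does admit one. Both results extend beyond the rationally connected case if the classical Cone Conjecture holds in the dimension of the MRC quotient.
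\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lazi\'c, Stenger and Xie \cite{LSX26a,LSX26b} extended the Morrison--Kawamata Cone Conjecture to klt Calabi--Yau generalised pairs, with Cremona isometries in place of automorphisms, and proved it for very general pairs of dimension two. In \cite{LSX26c} they showed that it can fail on special pairs. For Sakai surfaces their results give a complete answer.

\begin{thm*}[\cite{LSX26b,LSX26c}]
The Cremona isometries of a Sakai surface act on its nef cone with a rational polyhedral fundamental domain if and only if no $(-2)$-curve is disjoint from the anticanonical divisor.
\end{thm*}

We prove such a dichotomy in every dimension. There is no classification to rely on, so we use the following notion. A pair is \emph{generic} if, whenever its small $\Q$-factorial modifications form a Zariski dense set of fibres of a family whose very general fibre has the same Picard number, a dense subset of these fibres have the same pseudoeffective cone as the very general one. See Definition \ref{dfn:envelope}; for Sakai surfaces this is the usual notion, by Remark \ref{rem:sakai}.

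Let $\Lambda(X)\subseteq N^1(X)_\R$ be the lattice of classes of Weil divisors. The group $\Cr(X)$ of \emph{Cremona isometries} consists of the automorphisms of $\Lambda(X)$ which preserve $K_X$, the volume function and the closed movable cone. We write $\Eff^+(X)$, $\Mov^+(X)$ and $\Nef^+(X)$ for the cones spanned by the rational points of the corresponding closed cones.

Two standard hypotheses appear. The first, $(\mathrm{MK}_m)$, is the classical effective Cone Conjecture for terminal $K$-trivial varieties of dimension $m$; it holds for $m\leq2$. The second, $(\mathrm{MM}_{n-1})$, is the existence of relative minimal models for smooth varieties of dimension $n-1$. It holds for $n\leq5$, and it follows for all $n$ from the existence of good minimal models announced by OpenAI, see \cite[\S1]{Xu26}. Our main result is the following.

\begin{thmA}\label{thm:A}
Let $(X,B+M)$ be a $\Q$-factorial klt Calabi--Yau generalised pair of dimension $n$ whose MRC quotient has dimension $m$. Assume that $m\leq 2$, or more generally that $(\mathrm{MK}_m)$ holds. Then the following are equivalent:
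\begin{enumerate}[\normalfont (a)]
\item some subgroup of $\GL(\Lambda(X))$ acts on $\Eff^+(X)$ or on $\Mov^+(X)$ with a rational polyhedral fundamental domain,
\item $\Cr(X)$ acts on $\Eff^+(X)$ with a rational polyhedral fundamental domain,
\item the pair is generic.
\end{enumerate}
Under $(\mathrm{MM}_{n-1})$, they are also equivalent to {\normalfont (b)} with $\Mov^+(X)$ in place of $\Eff^+(X)$.
\end{thmA}

In particular, the equivalence of (a), (b) and (c) is unconditional for rationally connected pairs of any dimension. On very general pairs, in the sense of Definition \ref{dfn:verygeneral}, we also obtain the nef version of the conjecture. This applies, for instance, to a very general deformation of any rationally connected manifold with nef anticanonical class.

\begin{thmA}\label{thm:B}
In the setting of Theorem \ref{thm:A}, assume that $X$ is very general. Then there is a subgroup $\Gamma\subseteq\Cr(X)$ such that:
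\begin{enumerate}[\normalfont (i)]
\item $\Gamma$ has a rational polyhedral fundamental domain on $\Eff^+(X)$,
\item under $(\mathrm{MM}_{n-1})$, it has one on $\Mov^+(X)$, and it permutes the nef cones of the small $\Q$-factorial modifications of $X$ with finitely many orbits,
\item under $(\mathrm{MM}_{n-1})$, the stabiliser of $\Nef(X)$ in $\Gamma$ has one on $\Nef^+(X)$; this stabiliser preserves the intersection form and the effective cone.
\end{enumerate}
\end{thmA}

Finally, every failure of the conjecture looks like the one in \cite{LSX26c}.

\begin{thmA}\label{thm:C}
In the setting of Theorem \ref{thm:A}, the small $\Q$-factorial modifications of $X$ are Zariski dense in a family whose very general fibre $X_{\gen}$ satisfies the conclusions of Theorem \ref{thm:B}. Specialisation identifies $N^1(X_{\gen})_\R$ with $N^1(X)_\R$, and
$$\MovC(X)\subseteq\MovC(X_{\gen})\subseteq\Psef(X_{\gen})\subseteq\Psef(X).$$
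If the pair is not generic, then $X$ contains a non-movable prime divisor whose class is not pseudoeffective on $X_{\gen}$.
\end{thmA}

The proofs have two ingredients. Theorem \ref{thm:tiles} covers the big cone of any pair, generic or not, by polyhedral cones of bounded complexity. Theorem \ref{thm:maximal} shows that if the associated polarised models do not fill out a family with more moduli than $X$, then they fall into finitely many classes under automorphisms of the field $\C$. These automorphisms supply the Cremona isometries.

\medskip
\noindent{\sc Comparison with the literature}
\medskip

The closest result in higher dimensions is due to Xu \cite{Xu26}. Assuming the existence of good minimal models, he proves the classical Cone Conjecture for rationally connected klt Calabi--Yau pairs, which is the case $M=0$. His proof and that of Theorem \ref{thm:tiles} both combine $K_X$-negative contractions with the boundedness of Fano type fibrations, a method which goes back to \cite{BDS24,Bir23b}. His proof also uses that a bounded set of small modifications of a pair is finite up to isomorphism. The analogous finiteness fails for polarised Sakai surfaces, and Sections \ref{sec:envelopes} and \ref{sec:orbits} replace it.

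The use of a group coming from deformations rather than from automorphisms is familiar for Looijenga pairs \cite{GHK15,Li23}. The proof of Proposition \ref{prop:transfer} adapts arguments of \cite{dFH11,HMX13}, see also \cite[\S2.7]{Xu26}.

We do not prove $(\mathrm{MK}_m)$ for $m\geq3$. We work throughout with the rational hulls of the cones, and do not show that their boundary classes are effective. For $n\geq3$ we do not characterise the special pairs on which the nef version holds.

\section{Preliminaries}

Varieties are defined over $\C$ unless stated otherwise, and generalised pairs are projective and have rational coefficients.

\begin{notation}
Let $X$ be a normal $\Q$-factorial projective variety. For classes $D,D'\in N^1(X)_\R$ we write $D\preceq D'$ if $D'-D$ is pseudoeffective. An \emph{SQM} of $X$ is a small $\Q$-factorial projective modification. We identify the N\'eron--Severi spaces of all SQMs; this respects $\Lambda(X)$, $K_X$, $\Psef(X)$, $\MovC(X)$ and the volume. The \emph{degree} of a very ample divisor $A$ is $A^{\dim X}$. A prime divisor is \emph{exceptional} for a contraction if its image has codimension at least two.
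\end{notation}

\subsection{Calabi--Yau generalised pairs}
From now on, a \emph{CY pair} is a klt generalised pair $(X,B+M)$ with $K_X+B+M\equiv0$. Changing the nef part by a numerically trivial divisor, we assume that
$$K_W+B_W+M_W=0$$
on every birational model $W$. The pair has \emph{index $p$} if all its log discrepancies lie in $\frac1p\Z$. It is then $\frac1p$-lc, and $pM_W$ is nef and Cartier on a high resolution $W$. Birational contractions of $X$, and extractions of divisors of log discrepancy at most one, are again CY pairs of index $p$. We often denote the pair by $X$.

Let $X$ be a $\Q$-factorial CY pair. Then $K_X\preceq0$. A small multiple of any big class is the log canonical class of a klt pair with big boundary. So by \cite{BCHM10} every big class has a good minimal model, and the ample cones of the SQMs are dense in $\MovC(X)$. We call the pair \emph{terminal} if all exceptional divisors over $X$ have log discrepancy greater than one.

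\subsection{Boundedness}
We use four theorems of Birkar, in the following form.

\begin{thm}\label{thm:birkar}
Fix $n$, $p$ and $r$. There is an integer $c>0$ such that the following holds for every CY pair $X$ of dimension at most $n$ and index $p$.
\begin{enumerate}[\normalfont (a)]
\item Assume that $X$ is $\Q$-factorial. Let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$, and let $A_Z$ be very ample of degree at most $r$. Then there is a very ample $A\succeq f^*A_Z$ of degree at most $c$.
\item If $X$ is $\Q$-factorial and $N$ is a big Weil divisor, then $|cN|\neq\emptyset$.
\item If $K_X\equiv0$ and $N$ is a reduced ample divisor with $\vol(N)\leq r$, then there is a very ample $A\succeq N$ of degree at most $c$.
\item If $A$ is very ample of degree at most $r$, then there are a log resolution $\pi\colon W\to X$ to which the nef part descends, and a very ample $H\succeq M_W+\pi^*A$, such that $W$ and the support of $B_W$ have $H$-degree at most $c$.
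\end{enumerate}
\end{thm}

Part (a) is \cite[Theorem 2.3]{Bir24}, applied after adding to $B$ one half of the pullback of a general member of $|A_Z|$. Part (b) is \cite[Theorem 1.1]{Bir23a} on a minimal model of $N$, and (c) is \cite[Corollary 1.6]{Bir23a}. Part (d) is the theorem on descent of nef divisors \cite[Theorem 1.2]{Bir21}, applied with $A$ added to the nef part; the map $W\dto X$ is a morphism because $A$ descends to $W$.

\subsection{Group actions and fundamental domains}
\begin{lem}\label{lem:looijenga}
Let $\cC$ be a closed strictly convex cone with non-empty interior, and let $G$ be a linear group preserving $\cC$ and a lattice. If $G\cdot\Pi$ is dense in $\cC$ for a rational polyhedral cone $\Pi\subseteq\cC$, then $G$ has a rational polyhedral fundamental domain on $\cC^+$.
\end{lem}

\begin{proof}
By the Siegel property \cite[Theorem 3.8]{Loo14}, the translates of $\Pi$ have only finitely many distinct intersections with a given rational polyhedral cone in $\cC$. So $G\cdot\Pi$ contains the interior of $\cC$, and \cite[Proposition 4.1, Application 4.14]{Loo14} applies.
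\end{proof}

We say that a non-uniruled variety $R$ \emph{satisfies} $(\mathrm{MK})$ if, on every $\Q$-factorial terminal projective model $Y$ of $R$ with $K_Y\equiv0$, finitely many prime divisors span a cone whose translates under pseudoautomorphisms cover the big cone. Any two such $Y$ are isomorphic in codimension one. Hypothesis $(\mathrm{MK}_m)$ says that this holds whenever $\dim R=m$. For $m\leq2$ it follows from \cite{Kaw97} and \cite{GLSW24}.

\subsection{Two auxiliary lemmas}
\begin{lem}\label{lem:models}
Let $X$ be a $\Q$-factorial CY pair.
\begin{enumerate}[\normalfont (a)]
\item Every birational contraction $X\dto Z$ becomes a morphism on some SQM of $X$.
\item Let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$, and let $Z^+$ be a normal projective small modification of $Z$. Then $X\dto Z^+$ becomes a morphism on some SQM of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
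For (a), extract the contracted divisors from $Z$, using \cite[Lemma 4.5]{BZ16}.

For (b), let $H$ be very ample on $Z^+$, let $g\colon W\to Z^+$ be a morphism from a high resolution of $X$, and let $D$ be the pushforward to $X$ of a general member of $g^*|H|$. Since $-K_X$ is pseudoeffective and big over $Z$, the class $B+M+\eta D$ is big for every $\eta>0$. Hence a $D$-MMP terminates by \cite[Lemma 4.4]{BZ16}, and it ends with an SQM $X^+$ because $D$ is movable. Let $U$ be the largest open set on which $Z\dto Z^+$ is an isomorphism. The system $|D|$ is free on $f^{-1}(U)$, so the MMP is an isomorphism there.

The pullback of $D$ from $X^+$ to $W$ is therefore $g^*H+E$, where $E\geq0$ is nef over $Z^+$ and $g(E)$ has codimension at least two. By \cite[Lemma 3.3]{Bir12} we have $E=0$. Thus $g$ factors through $X^+$.
\end{proof}

The next lemma is implicit in \cite{FM20}. We include the argument because we need the index of the base.

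\begin{lem}\label{lem:base}
Let $X$ be a $\Q$-factorial CY pair of dimension at most $n$ and index $p$, and let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$. Then $Z$ is a CY pair of index $q$, where $q$ depends only on $n$ and $p$.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{Fil20} the canonical bundle formula makes $Z$ a CY pair. Let $D$ be a prime divisor on a resolution $Z'$ of $Z$, and let $g\colon W\to Z'$ be a morphism from a high log resolution of $X$. We work over a neighbourhood of the generic point of $D$. The log discrepancy $t$ of $D$ is the largest number such that $B_W+tg^*D$ has coefficients at most one.

Let $\Delta$ be obtained from $B_W$ by giving coefficient $1-\frac1{2p}$ to the horizontal divisors exceptional over $X$, and coefficient one to the components of $g^*D$. Then $E=\Delta-B_W-tg^*D$ is effective and misses some component of $g^*D$, and its horizontal part is exceptional over $X$. For small $\eta>0$ the pair $(W,\Delta-\eta g^*D+M_W)$ is klt, its generalised boundary is big over $Z'$, and its log canonical class is $E$ over $Z'$. Let $g'\colon X'\to Z'$ be a minimal model. The MMP contracts the horizontal part of $E$, and contracts no divisor outside $E$. The image of $E$ is thus vertical, relatively nef and misses a component of the fibre, so it is zero.

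Hence $X'$ is of Fano type over $Z'$, and the image $\Delta'=B_{X'}+tg'^*D$ of $\Delta$ has coefficients in $\frac1p\Z$. By \cite[Theorem 1.2]{FM20} there is $\Delta^+\geq\Delta'$ such that $(X',\Delta^++M_{X'})$ is lc and $q(K_{X'}+\Delta^++M_{X'})\sim0$, with $q=q(n,p)$. The difference $\Delta^+-\Delta'$ is a multiple of $g'^*D$, and log canonicity forces it to vanish. So $qt\,g'^*D$ is the divisor of a rational function. This function comes from $Z'$, whence $qt\in\Z$.
\end{proof}

\section{Bounded tiles}

\begin{dfn}
Let $X$ be a $\Q$-factorial CY pair. A class on $X$ is \emph{elementary} if it is the class of a prime divisor, or the pushforward of a nef Cartier divisor from a resolution. A \emph{frame} is the class $A$ of a very ample divisor on an SQM $X_A$ of $X$. Its \emph{tile} $\Pi(A)$ is the cone spanned by the elementary classes $G\preceq A$.
\end{dfn}

Elementary classes lie in $\Lambda(X)\cap\Psef(X)$, so tiles are rational polyhedral. The main result of this section needs no genericity.

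\begin{thm}\label{thm:tiles}
Fix $n$, $p$ and a variety $R$ which satisfies $(\mathrm{MK})$. There is a number $r$ with the following property. If $X$ is a $\Q$-factorial CY pair of dimension at most $n$ and index $p$ whose MRC quotient is birational to $R$, then every big class on $X$ lies in the tile of a frame of degree at most $r$.
\end{thm}

The inductive step rests on the following lemma, which includes the case of birational morphisms.

\begin{lem}\label{lem:lift}
Let $f\colon X\to Z$ be as in Lemma \ref{lem:base}, with $Z$ $\Q$-factorial, and let $A_Z$ be a frame on $Z$ of degree at most $r$. Then $X$ has a frame, of degree bounded in terms of $n$, $p$ and $r$, whose tile contains $f^*\Pi(A_Z)$, the $f$-exceptional divisors and $-K_X$.
\end{lem}

\begin{proof}
Put $d=\dim X$ and $e=\dim Z$. Let $Z^+$ be the SQM on which $A_Z$ is very ample, and let $f^+\colon X^+\to Z^+$ be given by Lemma \ref{lem:models}(b). The morphisms $f$ and $f^+$ have the same exceptional divisors. By Theorem \ref{thm:birkar}(a) there is a very ample $A\succeq f^{+*}A_Z$ on $X^+$ of bounded degree. We claim that $p(d+2)A$ is the required frame.

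Take general sections $u_0,\dots,u_e$ of $A_Z$ and $v_0,\dots,v_{d-e}$ of $A$. The form
$$\textstyle\bigwedge_{i=1}^{e} \mathrm d(u_i/u_0)\wedge\bigwedge_{j=1}^{d-e} \mathrm d(v_j/v_0)$$
is a non-zero section of $K_{X^+}+(e+1)f^{+*}A_Z+(d-e+1)A$. It vanishes along every exceptional divisor $E$, since the differential of $f^+$ has rank less than $e$ there. As $K_X\preceq0$, we get $E\preceq(d+2)A$. Using sections of $A$ alone, we get in the same way $B+M=-K_X\preceq(d+1)A$. So the elementary class $pM$ and the components of $B$ are all $\preceq p(d+1)A$.

Now let $G\preceq A_Z$ be elementary. If $G$ is a prime divisor, let $\widetilde G$ be the part of $f^*G$ which dominates $G$. If $G$ is the pushforward of a nef Cartier divisor $L$, pull $L$ back to a high resolution of $X$ and let $\widetilde G$ be its pushforward to $X$. In both cases $\widetilde G$ is a sum of elementary classes. Moreover, $f^*G-\widetilde G$ and $f^{+*}G-\widetilde G$ are effective and exceptional; in the second case this is the negativity lemma. Hence $\widetilde G\preceq f^{+*}G\preceq A$, and $f^*G$ lies in the tile.
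\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tiles}]
We use induction on $n$, for all $p$ at once. Let $P$ be a big class and let $\phi\colon X\dto X_1$ be a minimal model of $P$. Then $P-\phi^*\phi_*P$ is effective and exceptional. By Lemmas \ref{lem:models}(a) and \ref{lem:lift} we may replace $X$ by $X_1$, and assume that $P$ is nef.

\medskip
\emph{Step 1.} Here we treat the case $K_X\not\equiv0$.

Then $K_X$ is not pseudoeffective, so $K_X+\tau P$ lies on the boundary of $\Psef(X)$ for some $\tau>0$. Since $P$ is nef and big, \cite{BCHM10} gives a minimal model $\psi\colon X\dto X_2$ of this class, a contraction $f\colon X_2\to Z$ with $\dim Z<\dim X$, and an ample class $H$ on $Z$, such that
$$\tau P=-K_X+\psi^*f^*H+E$$
with $E$ effective and $\psi$-exceptional. The class $-K_{X_2}$ is big over $Z$. By Lemma \ref{lem:base}, $Z$ is a CY pair of bounded index. Its MRC quotient is birational to $R$, as the general fibres of $f$ are rationally connected. By Lemma \ref{lem:models}(b) we may pass to a small $\Q$-factorialisation of $Z$, on which $H$ is big. By induction, $H$ lies in the tile of a frame of bounded degree. We conclude by applying Lemma \ref{lem:lift} first to $f$ and then, through Lemma \ref{lem:models}(a), to $\psi$.

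\medskip
\emph{Step 2.} Here we treat the case when $K_X\equiv0$ and $X$ is canonical.

Then $X$ is not uniruled, so it is birational to $R$. Fix a $\Q$-factorial terminal $K$-trivial model $Y$ of $R$, and prime divisors $D_1,\dots,D_l$ on $Y$ as in $(\mathrm{MK})$. There is a birational contraction $\pi\colon Y\dto X$; let $F$ be the sum of its exceptional divisors. After composing $\pi$ with a pseudoautomorphism, we have $\pi^*P+F\equiv\sum\lambda_jD_j$ with $\lambda_j\geq0$. The divisor $F$ is contained in the negative part of the Nakayama--Zariski decomposition of this class, so its components are among the $D_j$. Thus, up to SQMs, $X$ is one of finitely many contractions of $Y$. On each of them choose a frame $A$ with $\pi_*D_j\preceq A$ for all $j$. Then $P\in\Pi(A)$.

\medskip
\emph{Step 3.} Here we treat the case when $K_X\equiv0$ and $X$ is not canonical.

Now $B=0$ and the nef part is numerically trivial. Let $\pi\colon\widetilde X\to X$ be a $\Q$-factorial extraction of one divisor $G$ of log discrepancy less than one. Then $-K_{\widetilde X}\equiv bG$ with $b\geq\frac1p$. By Step 1, $\pi^*P$ lies in the tile of a frame $\widetilde A$ of bounded degree. Pushing forward, $P$ is a non-negative combination of elementary classes which are $\preceq N:=\pi_*\widetilde A$. It suffices to find a frame $A\succeq N$ of bounded degree.

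We first bound $\vol(N)$. Put $d=\dim X$. As $G\preceq p(d+1)\widetilde A$, the couples $(\widetilde X_{\widetilde A},G)$ are bounded. Let $W$ be a log resolution, let $S$ be the reduced sum of $G$ and the exceptional divisors, and let $A_W$ be the pullback of a general member of $|\widetilde A|$. We may choose $(W,S+A_W)$ in finitely many log smooth families with connected bases. The class $K_W+(1-\frac1{2p})S$ is represented by an effective divisor with support $S$, and $S$ consists of exactly the divisors contracted by $W\dto X$. Therefore
$$\vol\big(K_W+(1-\tfrac1{2p})S+\eta A_W\big)=\eta^{d}\vol(N)\quad\text{for }0<\eta\ll1.$$
For each rational $\eta\in(0,1)$ the left side is constant in each family, by \cite[Theorem 1.8]{HMX13}. So $\vol(N)$ takes finitely many values.

The class $N$ is represented by a reduced divisor and lies in the interior of $\MovC(X)$, so its ample model is a small modification of $X$. Apply Theorem \ref{thm:birkar}(c) to this model, and then Theorem \ref{thm:birkar}(a) to a small $\Q$-factorialisation of it. This gives $A$.
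\end{proof}

\section{Envelopes}\label{sec:envelopes}

Fix a countable algebraically closed field $k\subseteq\C$. A \emph{family} consists of a smooth $k$-variety $T$, projective morphisms $\cW\to\cX\to T$ and a $\Q$-divisor $\cB$ on $\cW$, such that $(\cW,\cB)$ is log smooth over $T$, $\cX$ is flat over $T$ with normal fibres, and each $W_t\to X_t$ is birational. The fibre over $t\in T(\C)$ is a given CY pair if $X_t$ is the underlying variety, the nef part descends to $W_t$, and $B_{W_t}=\cB_t$.

A point of $T(\C)$ is \emph{$k$-generic} if it lies over the generic point of $T$, and a subset is \emph{$k$-dense} if it meets every non-empty open subset defined over $k$. All $k$-generic fibres are conjugate under $\Aut(\C/k)$. We freely shrink $T$ and make generically finite base changes. This preserves $k$-density, and lets us spread out any finite amount of data from the geometric generic fibre.

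Let $X$ be a $\Q$-factorial CY pair. Given a family, let $\Sigma\subseteq T(\C)$ be the set of points whose fibre is an SQM of the pair $X$. Suppose that $\Sigma$ is $k$-dense, and let $X'$ be a $k$-generic fibre. We make the following observations.
\begin{itemize}
\item $X'$ is a CY pair, because nefness of $-(K_{W_t}+\cB_t)$ passes from one fibre to the $k$-generic ones.
\item $X'$ is $\Q$-factorial, because a small $\Q$-factorialisation spreads out and is an isomorphism over the points of $\Sigma$.
\item The MRC quotients of $X$ and $X'$ have the same dimension, because the MRC fibration spreads out and uniruledness is invariant in smooth families \cite[IV.1.10]{Kol96}.
\item After spreading out a basis, we have specialisation maps $N^1(X')_\R\to N^1(X_t)_\R$. They are injective, since numerical triviality of $D$ is detected by $D\cdot H^{n-1}$ and $D^2\cdot H^{n-2}$ for an ample $H$.
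\end{itemize}

\begin{dfn}\label{dfn:envelope}
In this situation, $X'$ is an \emph{envelope} of $X$ over $k$ if $X$ and $X'$ have the same Picard number. We then identify $N^1(X')_\R$ with $N^1(X_s)_\R$ for $s\in\Sigma$. The pair $X$ is \emph{generic} if, for every $k$ and every family defining an envelope $X'$ in which $\Sigma$ is Zariski dense in $T_\C$, we have $\Psef(X_s)=\Psef(X')$ for all $s$ in a Zariski dense subset of $\Sigma$.
\end{dfn}

In what follows we always assume that $K_{X'}$ and a $\Q$-factorial terminal model of $X'$ have been spread out. The latter gives morphisms $\cW\to\widetilde\cX\to\cX$, where the exceptional divisors $E_j$ of $\widetilde\cX\to\cX$ are $\Q$-Cartier and restrict to the prime exceptional divisors on each fibre. For $s\in\Sigma$ the variety $\widetilde X_s$ is then $\Q$-factorial, and all its rational divisor classes extend to $\widetilde\cX$. It is terminal, as this can be read off from $(\cW,\cB)$.

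\begin{prop}\label{prop:transfer}
Let $X'$ be an envelope of $X$, and let $s\in\Sigma$.
\begin{enumerate}[\normalfont (a)]
\item We have $\Psef(X')\subseteq\Psef(X_s)$ and $\MovC(X_s)\subseteq\MovC(X')$. Moreover $\vol_{X'}\leq\vol_{X_s}$, with equality on $\MovC(X_s)$.
\item Let $L$ be an ample divisor on an SQM $X^+$ of $X_s$. Then there is a flat polarised family over a smooth curve whose special fibre is $X^+$, polarised by a multiple of the class of $L$, and whose very general fibres are small modifications of conjugates of $X'$.
\end{enumerate}
\end{prop}

\begin{proof}
The inequality of volumes and the first inclusion follow from semicontinuity. Pull the family back to a smooth affine complex curve $C\to T_\C$ through $s$ and a $k$-generic point, and let $0\in C$ map to $s$. Very general points $t\in C$ are $k$-generic. We shrink $C$ around $0$ when needed.

\medskip
\emph{Step 1.} Let $P$ be a $\Q$-Cartier divisor on $\widetilde\cX$ which is big over $C$, and assume that $P_0\in\MovC(\widetilde X_0)$. We show that $P_t$ is movable, that $\vol(P_t)=\vol(P_0)$, and that the ample models of $P_0$ and $P_t$ are fibres of a flat family.

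Write the pullback of $P$ to $\cW$ as $H+F$ up to $\Q$-linear equivalence, with $H$ ample and $F\geq0$ not containing $W_0$. For $\eta>0$, the divisor $-(K_\cW+\cB)+\eta H$ is ample near $W_0$; let $\Theta$ be a general effective representative with small coefficients. Let $\Delta$ be the pushforward of $\cB+\Theta+\eta F$ to $\widetilde\cX$. Then $\Delta\geq0$ and $K_{\widetilde\cX}+\Delta\sim_\Q\eta P$. For $\eta\ll1$ the pair $(\widetilde X_0,\Delta_0)$ is klt and terminal, and $(\widetilde\cX,\Delta+\widetilde X_0)$ is plt.

Take a small $\Q$-factorialisation and run a $P$-MMP over $C$, which terminates by \cite{BCHM10}. The special fibre stays normal, and its log discrepancies do not decrease. We claim that it stays a terminal small modification of $\widetilde X_0$. It acquires no new divisor, since such a divisor would have log discrepancy at most one. It loses no divisor, since such a divisor would be covered by $P_0$-negative curves, whereas $P_0$ is movable. This proves the claim. In particular, no horizontal divisor is contracted.

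On the last model $P$ is nef and big over $C$. So $P_t$ is movable, and both volumes equal the top self-intersection number. By Kawamata--Viehweg vanishing, the relative ample model restricts to the ample models of the fibres.

\medskip
\emph{Step 2.} We show that in Step 1 it suffices to assume that $P_0$ is big and movable.

Let $A$ be ample over $C$, and put $P(u)=(1-u)A+uP$. As long as $P(u)$ is big over $C$, Step 1 and continuity give $\vol(P(u)_t)=\vol(P(u)_0)$. The right side has a positive lower bound on $[0,1]$. Hence $P(u)$ is big over $C$ for all $u\in[0,1]$.

\medskip
\emph{Step 3.} We finish the proof.

Let $L$ be as in (b), and extend its class to $\cX$. Its pullback under $\widetilde X_0\dto X^+$ is big and movable, with ample model $X^+$. It is the restriction of $P=\pi^*L-\sum c_jE_j$ for some $c_j\geq0$, where $\pi\colon\widetilde\cX\to\cX$. By Steps 1 and 2 the class $L_t=\pi_*P_t$ is movable, and
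$$\vol(L_t)\geq\vol(P_t)=\vol(P_0)=\vol(L_0)\geq\vol(L_t).$$
The rays spanned by such classes $L$ are dense in $\MovC(X_s)$, which gives (a). In particular $L_t$ lies in the interior of the movable cone, so its ample model is a small modification of $X_t$. As the volumes agree, this is also the ample model of $P_t$, by \cite[Theorem A]{FKL16}. This gives (b).
\end{proof}

\begin{cor}\label{cor:equal}
For $s\in\Sigma$, the equalities $\Psef(X_s)=\Psef(X')$, $\MovC(X_s)=\MovC(X')$ and $\vol_{X_s}=\vol_{X'}$ are equivalent.
\end{cor}

\begin{proof}
The third implies the first. Assume the first. Let $P$ be ample on an SQM of $X'$, and let $P=Q+N$ be its Nakayama--Zariski decomposition on $X_s$. Then
$$\vol_{X'}(P)\leq\vol_{X_s}(P)=\vol_{X_s}(Q)=\vol_{X'}(Q).$$
As $N$ is pseudoeffective on $X'$, the function $\vol_{X'}$ is constant on the segment $[Q,P]$. Differentiating at $P$ gives $P^{n-1}\cdot N=0$ on that SQM, so $N\equiv0$. Thus $P\in\MovC(X_s)$, and the second equality follows.

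Assume the second. Let $P$ be big on $X'$, with Nakayama--Zariski decomposition $P=Q+N$ on $X'$. The two volume functions are of class $C^1$ near $Q$ by \cite{BFJ09}, and they agree on the movable cone. So they have the same derivative at $Q$ in the direction $N$, namely zero. Concavity of $\vol_{X_s}^{1/n}$ now gives $\vol_{X_s}(P)\leq\vol_{X_s}(Q)=\vol_{X'}(P)$. Hence the two functions agree on $\Psef(X')$. In particular $\vol_{X_s}$ vanishes on the boundary of this cone, and therefore outside it.
\end{proof}

For a complex projective variety $V$, let $\var_k(V)$ be the least transcendence degree over $k$ of a field $k\subseteq F\subseteq\C$ over which $V$ is defined. Numerical classes and ample models are defined over any algebraically closed field of definition. So, among CY pairs, $\var_k$ is invariant under small modifications, as well as under conjugation.

\begin{dfn}\label{dfn:verygeneral}
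The pair $X$ is \emph{$k$-maximal} if $\var_k(X')\leq\var_k(X)$ for every envelope $X'$ of $X$ over $k$. It is \emph{very general} if, for some ample divisor $L$, there is no flat polarised family over a curve with special fibre $X$, polarised by a multiple of the class of $L$, whose very general fibres underlie CY pairs and have larger $\var_{\overline\Q}$ than $X$.
\end{dfn}

\begin{lem}\label{lem:hull}
Let $X$ be a $\Q$-factorial CY pair.
\begin{enumerate}[\normalfont (a)]
\item If $X$, embedded by a complete linear system, is a $\overline\Q$-generic point of a component of the Hilbert scheme, then $X$ is very general.
\item If $X$ is very general, then it is $\overline\Q$-maximal.
\item For every $k$, the pair $X$ has a $k$-maximal envelope.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L$ be very ample on $X$. Let $\mathcal V$ be a polarised family with special fibre $X$ as in Definition \ref{dfn:verygeneral}, restricted to a small disc. A multiple of $c_1(L)\in H^2(X,\Z)=H^2(\mathcal V,\Z)$ maps to zero in $H^2(\mathcal V,\cO)$, hence so does $c_1(L)$. As $X$ has rational singularities, $H^1(X,\C)\to H^1(X,\cO)$ is surjective, and therefore so is $H^1(\mathcal V,\cO)\to H^1(X,\cO)$. Thus $L$ extends to $\mathcal V$. Its sections extend too, because $H^1(X,L)=0$. So the family is induced by a map from the disc to the Hilbert scheme of $X$ in the embedding by $|L|$.

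If $X$ is a $\overline\Q$-generic point of a component, then so are the images of all but countably many points of the disc. This proves (a). Part (b) follows from Proposition \ref{prop:transfer}(b). The same proposition and the previous paragraph show that $\var_k$ is bounded on the envelopes of $X$, by the dimension of the Hilbert scheme. So for (c) it suffices to show that an envelope $X''$ of an envelope $X'$ of $X$ is an envelope of $X$.

Let $T''$ and $T'$ be the bases of the two families, and let $U\subseteq T''$ be a non-empty open subset. Some fibre over $U$ is an SQM of the $k$-generic fibre $X'$. Spreading out this small modification, we get a $k$-variety $V$, a morphism $V\to U$ and a dominant morphism $V\to T'$, such that over each point of $V(\C)$ the two fibres are crepantly isomorphic in codimension one. Some point of $V(\C)$ maps to a point of $T'$ whose fibre is an SQM of $X$. The corresponding fibre over $U$ is a small modification of $X$. Its Picard number is at least that of $X''$, which is that of $X$, so it is $\Q$-factorial.
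\end{proof}

\section{Finitely many orbits}\label{sec:orbits}

Let $X$ be a $\Q$-factorial CY pair. Consider the birational self-maps of the $k$-scheme $X$ which are isomorphisms in codimension one and cover an element of $\Aut(\C/k)$. They induce a subgroup $\Gamma\subseteq\Cr(X)$, which permutes the elementary classes, the frames, the tiles and the nef cones of the SQMs. An element of $\Gamma$ which preserves $\Nef(X)$ comes from an automorphism of the $k$-scheme $X$, so it preserves the intersection form and the effective cone.

\begin{thm}\label{thm:maximal}
Let $X$ be a $k$-maximal $\Q$-factorial CY pair of dimension $n$ whose MRC quotient satisfies $(\mathrm{MK})$. Then the conclusions of Theorem \ref{thm:B} hold for $\Gamma$.
\end{thm}

The key point is the following lemma.

\begin{lem}\label{lem:orbits}
Let $X$ be a $k$-maximal $\Q$-factorial CY pair, and fix $r$. Then $\Gamma$ has finitely many orbits on the set of frames of degree at most $r$ whose tiles have non-empty interior.
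\end{lem}

\begin{proof}
Suppose that $A_1,A_2,\dots$ are such frames in distinct orbits. Let $p$ be the index of $X$, and let $\rho$ be its Picard number.

\medskip
\emph{Step 1.} We place the frames in a family which defines an envelope.

Let $A$ be one of the frames, and take $\pi\colon W\to X_A$ and $H$ as in Theorem \ref{thm:birkar}(d). The graph of $\pi$ has bounded degree, since $\pi^*A\preceq H$. The coefficients of $B_W$ lie in $\frac1p\Z$ and are less than one, and $B_W\cdot H^{n-1}=-(K_W+M_W)\cdot H^{n-1}$ is bounded. So they lie in a finite set. If $G\preceq A$ is elementary, then $c(A+G)$ is effective by Theorem \ref{thm:birkar}(b). As $\Pi(A)$ spans $N^1(X)_\R$, we find $\rho$ prime divisors of bounded degree on $X_A$ whose classes form a basis.

All these data are parametrised by a scheme of finite type over $k$. Let $T$ be a minimal closed subset defined over $k$ which contains the points corresponding to infinitely many $A_i$. Then $T$ is irreducible, and each non-empty open subset of $T$ has the same property. After shrinking $T$ and a base change, we obtain a family in which $\Sigma$ is $k$-dense. Let $X'$ be a $k$-generic fibre. The $\rho$ marked divisors show that the specialisation maps are surjective. So $X'$ is an envelope, and $\var_k(X')\leq\var_k(X)$.

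\medskip
\emph{Step 2.} We derive a contradiction.

The variety $X'$, with the numerical class of its polarisation, is defined over the function field of a $k$-variety $Q$ of dimension $\var_k(X')$. Spreading out, we find a polarised family over $Q$ and dominant morphisms $T'\to T$ and $T'\to Q$, such that the two numerically polarised families become isomorphic over $T'$. Infinitely many of our points lift to $T'(\C)$; let $q_i\in Q(\C)$ be their images. The variety $X_{A_i}$ is defined over $k(q_i)$, and
$$\var_k(X_{A_i})=\var_k(X)\geq\dim Q.$$
Hence every $q_i$ is $k$-generic. So these points are conjugate under $\Aut(\C/k)$, and so are the numerically polarised varieties $(X_{A_i},A_i)$. The corresponding frames then lie in one $\Gamma$-orbit, a contradiction.
\end{proof}

To pass to the movable and nef cones we use a standard argument of Shokurov. This is the only place where $(\mathrm{MM}_{n-1})$ enters.

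\begin{lem}\label{lem:geography}
Assume $(\mathrm{MM}_{n-1})$. Let $X$ be a $\Q$-factorial CY pair of dimension $n$, and let $\Pi$ be a cone spanned by finitely many elementary classes. Then $\Pi\cap\Nef(X^+)$ is rational polyhedral for every SQM $X^+$, and $\Pi$ meets the ample cones of only finitely many SQMs.
\end{lem}

\begin{proof}
Let $Q_0$ be the convex hull of small positive rational multiples of the generators. On every SQM, each $P\in Q_0$ is the log canonical class of an NQC klt generalised pair with real coefficients, and it has an NQC weak Zariski decomposition. So some $P$-MMP terminates, by \cite[Theorem 4.4]{LT22}. By \cite[\S3]{HL22}, the set $Q_0\cap\Nef(X^+)$ is a rational polytope, and every $P$-negative extremal ray contains a curve $C$ with $P\cdot C\geq-2n$.

We prove finiteness for every polytope $Q\subseteq Q_0$ by induction on $\dim Q$. By compactness we may work near a point $P_0\in Q\cap\MovC(X)$. A minimal model $X_0$ of $P_0$ is an SQM, and on it $P_0=\sum r_jN_j$ with $r_j>0$ and $N_j$ nef and Cartier. Choose $t\in(0,1)$ with $(1-t)r_j>2nt$ for all $j$. For $P_1\in\partial Q$ put $P_u=(1-u)P_0+uP_1$. By the bound on extremal rays, each step of a $P_t$-MMP from $X_0$ is trivial on all $N_j$, which thus stay nef and Cartier. So its output is a minimal model of $P_u$ for all $0<u\leq t$.

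Suppose that $P_u$ is ample on an SQM $X^+$ for some $0<u\leq t/2$. Then this output is $X^+$, so $P_t$ is nef and $P_{t/2}$ is ample on $X^+$. The classes $P_{t/2}$ lie in finitely many polytopes of smaller dimension, so there are finitely many such $X^+$. The classes $P_u$ with $0\leq u\leq t/2$ fill a neighbourhood of $P_0$ in $Q$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
Let $r$ be as in Theorem \ref{thm:tiles}. A big class which lies on no rational hyperplane belongs to the tile of a frame of degree at most $r$, and this tile has non-empty interior. By Lemma \ref{lem:orbits}, there is thus a cone $\Pi$ spanned by finitely many elementary classes such that $\Gamma\cdot\Pi$ is dense in $\Psef(X)$. Lemma \ref{lem:looijenga} gives (i).

Assume $(\mathrm{MM}_{n-1})$, and let $X_1,\dots,X_l$ be the SQMs whose ample cones meet $\Pi$. The ample cone of every SQM is a $\Gamma$-translate of one of these. The cones $\Pi_i=\Pi\cap\Nef(X_i)$ are rational polyhedral, and their translates are dense in $\MovC(X)$. Lemma \ref{lem:looijenga}, applied to $\sum\Pi_i$, gives (ii).

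For each $i$ such that $\Nef(X_i)$ is in the orbit of $\Nef(X)$, choose $g_i\in\Gamma$ with $g_i\Nef(X_i)=\Nef(X)$. The translates of $\sum g_i\Pi_i$ under the stabiliser of $\Nef(X)$ are dense in $\Nef(X)$. This gives (iii).
\end{proof}

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $n\geq2$. Both (b) and its version for $\Mov^+(X)$ imply (a).

\medskip
\emph{Step 1.} We show that (c) implies (b) and, under $(\mathrm{MM}_{n-1})$, its version for $\Mov^+(X)$.

Let $k$ be a countable algebraically closed field of definition of the pair. By Lemma \ref{lem:hull}(c) there is a $k$-maximal envelope $X_{\gen}$. Its MRC quotient has dimension $m$, so Theorem \ref{thm:maximal} applies to it and gives a group $\Gamma$. The set $\Sigma$ is $k$-dense and invariant under $\Aut(\C/k)$, hence Zariski dense in $T_\C$.

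By (c) there is $s\in\Sigma$ with $\Psef(X_s)=\Psef(X_{\gen})$. By Corollary \ref{cor:equal}, the movable cones and the volume functions agree as well. The lattices $\Lambda(X_s)$ and $\Lambda(X_{\gen})$ are commensurable, so a subgroup of finite index in $\Gamma$ lies in $\Cr(X_s)\cong\Cr(X)$. Finitely many translates of a fundamental domain for $\Gamma$ span a cone to which Lemma \ref{lem:looijenga} applies with $G=\Cr(X)$.

\medskip
\emph{Step 2.} Assume (a), for a group $G$ and a cone $\cC\in\{\Psef(X),\MovC(X)\}$. Take a family defining an envelope $X'$, with $\Sigma$ Zariski dense. For $s\in\Sigma$, choose a small modification $X_s\dto X$, and let $\iota_s\colon N^1(X')_\R\to N^1(X)_\R$ be the resulting isomorphism. We show that the cones $\iota_s^{-1}(\cC)$ take finitely many values.

Spread out ample Cartier divisors $A_1,\dots,A_\rho$ which form a basis of $N^1(X')_\R$, and put $A=\sum A_j$. For $x\in\cC$ put
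$$I(x)=\Lambda(X)\cap\cC\cap(x-\cC).$$
By the Hodge index theorem on $X_s$, a class $D\in I(\iota_sA)$ is determined by the integers $D\cdot A_j\cdot A^{n-2}$. These lie between $0$ and $A^n$. Hence
$$\#I(\iota_sA)\leq(A^n+1)^\rho\quad\text{for all }s\in\Sigma.$$
Choose $g_s\in G$ such that $g_s\iota_sA$ lies in the fundamental domain. The monoid of lattice points of this domain is finitely generated. If $x$ is a sum of $l$ non-zero generators, then the partial sums show that $\#I(x)>l$. Since $\#I$ is $G$-invariant, the classes $g_s\iota_sA$ lie in a finite set. So do the classes $g_s\iota_sA_j\in I(g_s\iota_sA)$. Thus there are finitely many maps $g_s\iota_s$, which proves the claim.

\medskip
\emph{Step 3.} We deduce (c).

By Step 2, $\iota_s^{-1}(\cC)$ is a fixed cone $\cC_0$ for all $s$ in a Zariski dense subset $\Sigma_0\subseteq\Sigma$.

Suppose that $\cC=\Psef(X)$. Let $P$ be an integral combination of the $A_j$ in the interior of $\cC_0$. By Theorem \ref{thm:birkar}(b) we have $h^0(X_s,cP)>0$ for all $s\in\Sigma_0$, with $c$ independent of $s$. By semicontinuity $h^0(X',cP)>0$. Thus $\cC_0\subseteq\Psef(X')$.

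Suppose that $\cC=\MovC(X)$. A linear system without fixed part on $X'$ spreads out to one on all fibres over an open set, and this set meets $\Sigma_0$. Thus $\MovC(X')\subseteq\cC_0$.

In both cases, Proposition \ref{prop:transfer}(a) and Corollary \ref{cor:equal} give $\Psef(X_s)=\Psef(X')$ for all $s\in\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Combine Lemma \ref{lem:hull}(b) and Theorem \ref{thm:maximal}. Note that $(\mathrm{MK})$ is needed here only for the MRC quotient of $X$ itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $X_{\gen}$ as in Step 1 of the proof of Theorem \ref{thm:A}, and any $s\in\Sigma$. The inclusions are given by Proposition \ref{prop:transfer}(a). If $\Psef(X_s)=\Psef(X_{\gen})$, then that step proves (b), so the pair is generic. Otherwise the class of some prime divisor on $X$ lies outside $\Psef(X_{\gen})$, and hence outside $\MovC(X)$.
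\end{proof}

\begin{rem}\label{rem:sakai}
Let $X$ be a Sakai surface, with $B=0$ and $M=-K_X$. Its effective cone is closed, and its nef cone equals $\Mov^+(X)$, by \cite[Theorem 3.1]{LSX26a}. An element of $\Cr(X)$ preserves the nef cone and the volume, hence the intersection form. So Theorem \ref{thm:A} and the theorem of \cite{LSX26b,LSX26c} quoted in the introduction show that $X$ is generic in the sense of Definition \ref{dfn:envelope} if and only if it is a generic Sakai surface.
\end{rem}

\end{document}
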